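\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\bog}{\mathfrak b}
\newcommand{\vf}{\varphi}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}

\title{Singular monopoles and the Casson invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

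\begin{abstract}
The moduli space of $SO(3)$ monopoles with two Dirac singularities is studied on an arbitrary integral homology three-sphere $Y$. After a small perturbation, if one is needed, it is the interior of a compact spin four-manifold whose boundary is $Y$ itself. Its signature is eight times the Casson invariant of $Y$. One third of the signature comes from flat connections, and two thirds from the configuration space integral of the theta graph.
\end{abstract}
\maketitle

\section{Introduction}

The purpose of this article is to extract three-dimensional topology from a moduli space of singular monopoles. On $S^1\times\Sigma$ these spaces were identified with spaces of stable meromorphic pairs by Charbonneau and Hurtubise \cite{CH} and, for general gauge groups, by Smith \cite{Sm}. That description rests on the complex structure of $\Sigma$. No such structure is assumed here.

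\begin{theorem}\label{main}
Let $Y$ be an oriented integral homology three-sphere, with a Riemannian metric that is flat near two points $p\ne q$. Let $\M$ be the moduli space of $SO(3)$ monopoles on $Y$ with Dirac singularities of weight one at $p$ and $q$. If the Bogomolny equation is not regular, perturb it slightly on a compact part of $\M$.
\begin{enumerate}
\item $\M$ is the interior of a compact spin four-manifold with boundary $Y$.
\item If $\M$ has its determinant line orientation, normalized so that the oriented boundary is $Y$, then
\[\sign\M=8\lambda(Y),\]
where $\lambda$ is the Casson invariant.
\end{enumerate}
\end{theorem}

The Rokhlin invariant of $Y$ is one eighth of the signature of any spin filling, taken modulo $2$, and $\lambda$ is an integer lift of it. The theorem says that the Bogomolny equation produces a spin filling for which the same formula gives $\lambda$, with no reduction modulo $2$. In the other direction, it forces topology on the space of monopoles. For example $b_2(\M)\ge8|\lambda(Y)|$. It is not claimed that $\M$ is connected.

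The method is as follows. A monopole with large Higgs field is nearly abelian outside one small core, and the position of the core identifies the end of $\M$ with $Y\times(0,\infty)$. The signature is then a relative Pontryagin number of an index bundle. The families index theorem splits this number into a term from the singular points and a term from the end. When $p$ and $q$ collide, the first term concentrates on Eguchi--Hanson spaces, one for each flat connection, and Taubes's theorem \cite{Ta} evaluates it as $8\lambda$. On the end, the Chern class of the family of abelian fields is twice the propagator of Chern--Simons perturbation theory. The theorem of Kuperberg and Thurston \cite{KT,Le} then gives $16\lambda$. Thus $3\sign\M=8\lambda+16\lambda$.

The idea of studying three-manifolds through the Bogomolny equation goes back to Braam \cite{Br} and Floer \cite{Fl}. On a closed manifold one must allow singularities. These were introduced by Kronheimer \cite{Kr}, and they are the 't Hooft operators of Kapustin and Witten \cite{KW}. Pauly \cite{Pa} computed the virtual dimension of the moduli spaces. Global descriptions are known in the presence of a transverse complex structure \cite{CH,Sm,BH}. For general metrics the closest earlier result is that of Esfahani \cite{Es}, who constructs singular monopoles on rational homology spheres by gluing. That construction gives existence, but does not determine the ends or any global invariant of the moduli space.

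Part (1) is modelled on Donaldson's collar theorem \cite{Do,FU}. A feature of the present proof is that reducible solutions are used to count the sheets of all the covering maps that occur. Part (2) recalls the formula of Fintushel and Stern \cite{FS}, extended by Neumann and Wahl \cite{NW}, which expresses $\lambda$ for certain links of singularities through the signature of the Milnor fibre. A purely topological use of signatures in the two-point configuration space is due to Moriyama \cite{Mo}.

Section 2 fixes notation and states the results quoted from the literature. Section 3 describes limits of monopoles and of their deformations. Part (1) is proved in Section 4. Section 5 computes the contribution of the flat connections, and Section 6 completes the proof of part (2).

\section{Background and basic objects}

Write $Y^*=Y\setminus\{p,q\}$ and identify $\mathfrak{so}(3)$ with $\R^3$ and its cross product. The Laplacian is $\Delta=\operatorname{div}\operatorname{grad}$, and unlabelled norms are $L^2$ norms. In formulas for characteristic numbers, $\pm$ denotes a sign that is \emph{independent of $Y$ and of all choices}. Slices, Uhlenbeck's theorems, determinant lines and Kuranishi perturbations are used as in \cite{DK}.

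\subsection{Singular monopoles}
A configuration $c=(A,\Phi)$ consists of a connection on, and a section of, an oriented Euclidean bundle $E$ of rank three. It is a \emph{monopole} if
\[\bog(c):=*F_A-d_A\Phi=0 .\]
On a Euclidean domain let $U=\sum 1/(2r_i)$, where $r_i$ is the distance to a point $p_i$. The Gibbons--Hawking metric $Ug+U^{-1}\theta^2$ lives on a four-manifold with a circle action, which has one fixed point over each $p_i$. For one point this is flat $\R^4$, and for two it is the Eguchi--Hanson space. Put $\Xi=\Phi/U$. The invariant connection $A-\Xi\theta$ is anti-self-dual exactly when $\bog(c)=0$, and its curvature is then identified with $\nabla\Xi$ \cite{Kr}.

\begin{definition}
A configuration has a \emph{Dirac singularity of weight $k$} at $p_i$ if its lift extends over the fixed point and the circle rotates the fibre there with weight $k\geq0$.
\end{definition}

In that case $\Xi$ is smooth upstairs and has norm $k$ at the fixed point. Singularities have weight one unless stated otherwise. Near a singular point, Sobolev spaces and smooth convergence refer to the lifts. Let $L_p$ and $L_q$ be the oriented planes $\Xi^\perp$ at the two fixed points. The bundle $\Phi^\perp$ has the same degree $\pm1$ on small spheres about $p$ and $q$. Hence \emph{$\Phi$ always has a zero in $Y^*$}.

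Write $\vf=|\Phi|$ and $\hat\Phi=\Phi/\vf$. The \emph{mass} $m$ is the root mean square of $\vf$ over $Y$. A monopole satisfies $d_A^*d_A\Phi=0$. Therefore $\Delta\vf^2=2|F_A|^2$ away from the singular points, and
\begin{equation}\label{mu}
\Delta\vf=\mu-2\pi\textstyle\sum\delta_{p_i}.
\end{equation}
Here $\mu$ is a nonnegative measure, equal to $\vf|\nabla\hat\Phi|^2$ where $\Phi\neq0$. In particular $\mu(Y)=4\pi$. On a Euclidean domain with singularities of any weights $k_i$ one finds in the same way
\begin{equation}\label{action}
\Delta(\vf^2/U)=2U|\nabla\Xi|^2-2\pi\textstyle\sum k_i^2\delta_{p_i}.
\end{equation}
The first term on the right is a constant multiple of the action density of the lift, pushed down to three dimensions.

The axis of a nontrivial automorphism of $c$ is a parallel line field containing $\Phi$. It is orientable because $H^1(Y^*;\mathbb Z/2)=0$. So the stabilizer of $c$ is trivial or a circle. In the second case $c$ is \emph{reducible}, and $\Phi=\phi n$ with $n$ a parallel unit section. For a monopole, $\phi$ is harmonic with poles $1/(2r_p)$ and $-1/(2r_q)$. It determines $c$ because $H_1(Y)=0$. The reducible monopoles thus form a line, parametrized by the mean value $t$ of $\phi$, on which $m^2=t^2+\mathrm{const}$.

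\subsection{The deformation operator}
Fix a nonzero function $\nu\ge0$, supported away from $p$, $q$ and the special balls and arcs chosen later. On the noncompact model spaces take $\nu=0$. On $E$-valued pairs of a one-form and a function define
\[\eth_A(a,\phi)=(*d_Aa-d_A\phi,\ -d_A^*a+\nu\phi),\qquad D=\eth_A+\operatorname{ad}\Phi .\]
The first component of $D$ is the linearization $d_1$ of $\bog$. A monopole is \emph{regular} if $d_1$ is onto. The second component is $d_0^*+\nu\phi$, where $d_0\zeta=-(d_A\zeta,[\Phi,\zeta])$. The operator $D$ is Fredholm of index $4$ \cite{Pa,Yo}.

Applying the second component to $d_0\zeta$ and pairing with $\zeta$ gives $\|d_0\zeta\|^2$. So it is a valid gauge condition, and at an irreducible monopole $\ker D=\ker d_1/\operatorname{im}d_0$. At every monopole, $D$ is onto if and only if $d_1$ is. For a reducible this uses $D(0,n)=(0,\nu n)$.

After complexification, $\eth_A$ is the Dirac operator twisted by $S\otimes E$, plus the term in $\nu$. Here $S$ is the spinor bundle. Write $\operatorname{ad}\Phi=i\Psi$, so that $\Psi$ is Hermitian with eigenvalues $0,\pm\vf$. For real $T$ put $D_T=\eth_A+i(\Psi+T)$. At a monopole, and with $\nu$ omitted, the Weitzenb\"ock formula is
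\begin{equation}\label{weitz}
\|D_T^*\xi\|^2=\|\nabla\xi\|^2+\|(\Psi+T)\xi\|^2+\int\Ric(\xi,\xi).
\end{equation}
In particular all monopoles are regular if $\Ric\ge0$ and $\Ric>0$ somewhere.

Let $\check Y$ be $Y$ minus a point, with a metric that is Euclidean outside a compact set. Two facts about the untwisted operator $\eth$ will be used repeatedly:
\begin{equation}\label{vanish}
\begin{gathered}
\text{$\eth$ is invertible on a homology sphere, and}\\
\text{a solution of $\eth u=0$ on $\check Y$ that tends to zero at infinity vanishes.}
\end{gathered}
\end{equation}
In both cases $\phi$ is harmonic. It vanishes because $\int\nu\phi=0$ in the first case, and by the maximum principle in the second. Then $a=df$ with $f$ harmonic. On $\check Y$ the function $f$ has sublinear growth on a Euclidean end, so it has a limit at infinity. In both cases $f$ is constant.

\subsection{Euclidean models}
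A monopole on $\R^3$ with $\vf\to1$ and finite energy outside a ball has \emph{non-abelian charge one} if $\mu(\R^3)=4\pi$.

\begin{theorem}\label{models}
\leavevmode
\begin{enumerate}
\item[(a)] \cite{JT,AH,Ca} A smooth monopole of charge one is a translate of the BPS monopole, which has $\vf=\coth r-1/r$. For $0\le T\le\frac12$ the $L^2$ kernel of $D_T$ has dimension four. For $T=0$ it is spanned by the three translations and $(d_A\Phi,0)$.
\item[(b)] \cite{Kr,CK,CD,CLS} The monopoles of non-abelian charge one with one singularity, framed at infinity, form the Taub--NUT space $N_1\cong\C^2$. The circle of frames acts by scalars. Rotations act in the standard way on the quotient $\R^3$. As a point of this quotient tends to infinity, the monopole recentred at that point converges to the BPS monopole.
\item[(c)] \cite{Na,KN} On the Eguchi--Hanson space consider the $SO(3)$ instantons with $w_2=0$, trivial limit at infinity, and the same action as the lift of the dipole $\Phi=(\frac1{2r_p}-\frac1{2r_q})n$. Framed at infinity, they form $N_2\cong T^*S^2$, with $SO(3)$ acting in the standard way by change of frame. All are lifts of monopoles with two singularities. The zero section is the orbit of the dipole. Along the end of $N_2$ the monopoles converge locally to the abelian one with $\vf=U$.
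\end{enumerate}
In (b) and (c) the tangent spaces are the $L^2$ kernels of $D$.
\end{theorem}

By unique continuation, restriction to a ball embeds compact parts of these spaces in a space of framed configurations on the ball. The frame is taken at a finite point for this purpose. The same holds for the other moduli spaces below, under restriction to the complement of a ball. A \emph{retraction} means the projection of a thin tubular neighbourhood onto such an image, chosen equivariantly when a group of frames acts.

\subsection{Two descriptions of the Casson invariant}
A flat $SO(3)$ connection on $Y$ lifts uniquely to $SU(2)$. It is trivial or has trivial stabilizer, and the irreducible ones form a compact set.

\begin{theorem}[Taubes \cite{Ta}]\label{taubes}
After a small generic perturbation of the Chern--Simons functional there are finitely many irreducible critical points. Counted with the signs given by spectral flow from the trivial connection, their number is $\pm2\lambda(Y)$.
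\end{theorem}

This is also the Euler number of $\bog$ near the irreducible flat connections, in the space of smooth configurations modulo gauge. Indeed the perturbed gradient is orthogonal to $d_A\Phi$, so the irreducible solutions of the perturbed Bogomolny equation have $\Phi=0$. The linearization there is Taubes's extended Hessian.

Let $\tau$ be a framing of $\check Y$ that is standard on the end. Let $X$ be an oriented cobordism, relative to the boundary sphere, from a large Euclidean ball to the corresponding part of $\check Y$. Define $p_1(\tau)$ by
\begin{equation}\label{hirz}
p_1(X,\tau)=3\sign X+p_1(\tau),
\end{equation}
where the left side is the relative Pontryagin number. The Gauss map $(y-x)/|y-x|$ defines a map to $S^2$ on the boundary of the compactified space $C_2$ of pairs $x\ne y$ in $\check Y$, with $\tau$ used along the diagonal. A \emph{propagator} is a closed two-form $\omega$ on $C_2$ that restricts on the boundary to the pullback of the area form of total mass one.

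\begin{theorem}[Kuperberg--Thurston \cite{KT}, see Lescop \cite{Le}]\label{theta}
For any propagator,
\[\Theta(Y,\tau):=\int_{C_2}\omega^3=6\lambda(Y)+\tfrac14p_1(\tau).\]
\end{theorem}

The sign convention for $\lambda$ is the one used in this formula.

\section{Limits of monopoles}

Sequences are replaced by subsequences without comment, and their index is usually suppressed. A limit \emph{at scale $r$} is taken after dividing distances by $r$ and multiplying $\Phi$ by $r$.

\subsection{Two geometries}
The first geometry to be considered is a compact family of metrics on $Y$, fixed and flat near $p$ and $q$.

For the second, give $S^3$ an $O(3)$-invariant metric with poles $p,q$, with $\Ric\ge0$, and with $\Ric>0$ somewhere. Take it flat on large balls about the poles, as in the smoothed double of a Euclidean ball. Fix an arc $\gamma$ from $p$ to $q$, and concentric Euclidean balls $B_r$, $r\le2$, disjoint from $\gamma$. Scale $\check Y$ to be Euclidean from radius one onwards. Let $Y_\delta\cong Y$ be obtained by replacing $B_\delta$ with the compact part of $\check Y$, shrunk by the factor $\delta$. This part is called the \emph{defect}.

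Let $\rho$ be the distance to the centre of $B_2$, set equal to $\delta$ on the defect. Put $Y^\circ=\{\rho\le1\}$ and $\Omega=\{\rho\ge1\}$. Fix uniformly Lipschitz collapse maps $\pi:Y_\delta\to S^3$, equal to the identity for $\rho\ge2\delta$.

In both geometries the Sobolev and Poincar\'e constants are uniform. So the Green function satisfies $-C\le G(x,y)\le C/d(x,y)$. Solving \eqref{mu} with it gives
\begin{equation}\label{apriori}
\vf\le m+C+\frac1{2r_p}+\frac1{2r_q},\qquad \frac1{r^3}\int_{B(y,r)}|\vf-m|\le\frac Cr\quad(r\le1).
\end{equation}

\subsection{Compactness}

\begin{lemma}\label{compact}
On a fixed ball, smooth monopoles with $\vf\le C$ are precompact modulo gauge in $C^\infty_{loc}$, and $|F_A|\le C'\sup\vf$ on a smaller ball. Monopoles with one singularity and $\vf\le C+1/(2r)$ are also precompact.
\end{lemma}

\begin{proof}
The identity $\Delta\vf^2=2|F_A|^2$ bounds the curvature locally in $L^2$ by $\sup\vf$. This is subcritical in dimension three, so the first statement follows from Uhlenbeck's theorem and elliptic estimates.

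In the singular case, \eqref{action} bounds the action of the lifts. They converge away from the fixed point, and the limit extends over it with some weight $k$. The bound on $\vf$ gives $k\le1$. Also $k$ is odd, since $w_2(E)\ne0$ on small spheres. So $k=1$. The functions $\vf^2/U$ converge in $L^1$, so \eqref{action} shows that no action is lost at the fixed point. The lifts therefore converge smoothly.
\end{proof}

By \eqref{apriori} it follows that $m$ is a proper function on $\M$.

\begin{lemma}\label{quantum}
Consider a limit on $\R^3$ with $k\le2$ singularities, taken at scales $r\to0$ with $mr\to\kappa<\infty$. Assume $\kappa>0$ or $k=2$. Then either $\mu=0$, $\vf=\kappa+U$ and $\hat\Phi$ is parallel, or $\mu(\R^3)=4\pi$. In the second case the limit has finite energy outside a ball and $\vf\to\kappa$ if $\kappa>0$, and it belongs to $N_2$ if $\kappa=0$.
\end{lemma}

\begin{proof}
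By \eqref{apriori}, $\kappa+U-\vf$ is nonnegative and superharmonic, and its mean over a ball of radius $R$ is $O(1/R)$. So it is the Newtonian potential of $\mu$, and $\mu(\R^3)\le4\pi$. This settles the case $\mu=0$. The curvature of $\Phi^\perp$ is $\pm*d\vf+O(|\nabla\hat\Phi|^2)$. On a large sphere containing no zero of $\Phi$ this gives
\begin{equation}\label{flux}
\mu(\{|y|<R\})-2\pi k=2\pi d+O\Big(\int_{|y|=R}|\nabla\hat\Phi|^2\Big),\qquad d\equiv k \bmod 2 .
\end{equation}

Let $\kappa>0$. The potential is Lipschitz near infinity by Lemma \ref{compact}, so it tends to zero. Since $\int\vf|\nabla\hat\Phi|^2\le4\pi$, the error in \eqref{flux} tends to zero along a sequence of radii. Hence $\mu(\R^3)\in\{0,4\pi\}$. Testing $\Delta(\vf^2-\kappa^2)=2|F_A|^2$ against a cutoff at radius $R$ shows that the energy outside a ball is finite.

Let $\kappa=0$. Then $|\Xi|\le1$, and \eqref{action} shows that the lift has finite action. By removal of singularities at infinity, $|\nabla\Xi|=O(|y|^{-2})$, and $|\Xi|$ has a limit. If this limit is positive then $\mu(\R^3)<4\pi$, and \eqref{flux} gives $\mu=0$. If it is zero then $\mu(\R^3)=4\pi$ and the holonomy at infinity is trivial. In that case \eqref{action} shows that the action is that of the dipole. Finally $w_2=0$ upstairs, because the two weights have the same parity.
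\end{proof}

Thus a limit in which $\Phi$ has a zero uses up all of $\mu$.

\subsection{The defect}
Put $m_-=\delta^{-1/2}$ and $m_+=\delta^{-2}$. Let $\cA$ be the set of monopoles on $Y_\delta$ for which $m\le2m_-$, or $m\ge m_+/2$, or $\Phi$ has a zero with $\rho\ge\frac12$.

\begin{lemma}\label{three}
Let $\delta\to0$ and $c\in\cA$. Then either $m\delta\to\infty$, or the limit on $\check Y$ at scale $\delta$ is an irreducible flat connection with $\Phi=0$, or it is the trivial connection with constant $\Phi$.

For monopoles with a zero on $\gamma$, the same holds if $p,q,\gamma$ and the metric outside $B_2$ vary in a compact family. It also holds if $\gamma$ is a straight segment in a flat region and shrinks to a point.
\end{lemma}

\begin{proof}
Let $m\delta\to\kappa<\infty$. If $\kappa=0$, the limit has $\Phi=0$ and is flat. If $\kappa>0$, there is a zero away from the defect. Apply Lemma \ref{quantum} there, at scale $\min(1/m,d(p,q))$. It shows that the limit on $\check Y$ has $\mu=0$. So $\vf$ is harmonic and at most $\kappa$, with mean values tending to $\kappa$. Hence $\vf=\kappa$, $F_A=0$ and $\Phi$ is parallel. The holonomy is abelian and therefore trivial.
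\end{proof}

Measure the uniform distance, modulo gauge and at scale $\delta$, from the restriction of $c$ to the defect to the set of irreducible flat connections with $\Phi=0$. Choose $\eta_0>0$ so that no configuration at distance at most $2\eta_0$ has a nonzero parallel section. Let $\cE$ be the set of monopoles at distance less than $\eta_0$. Its members are irreducible, and $m\le C/\delta$ on $\cE$ by \eqref{apriori}. By Lemma \ref{three}, for small $\delta$ no member of $\cA$ has distance in $[\eta_0/2,2\eta_0]$. So $\cA\cap\cE$ is open and closed in $\cA$.

\begin{definition}
A sequence of monopoles is \emph{tame} if either it lies in the first geometry and $m\to\infty$, or it lies in $\cA\setminus\cE$ and $\delta\to0$.
\end{definition}

\begin{lemma}\label{invisible}
Let $M=\max(m,1)$ and consider a tame sequence with $M\delta\to0$. For a small fixed $\eta$ and $r_1=\eta/M$,
\[\sup_{\rho\le r_1}|F_A|\le C\sup_{\rho=r_1}|F_A| .\]
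The limit $c_\infty$ at scale $1/M$ extends smoothly over the defect point. In suitable gauges $c-\pi^*c_\infty\to0$ uniformly near the defect, at that scale.
\end{lemma}

\begin{proof}
Lemma \ref{compact} gives $|F_A|\le CM/\rho$. The Bochner formula for $d_A\Phi$ then gives $\Delta|F_A|\ge-CM\rho^{-1}|F_A|$ for $\rho>\delta$. For small $\eta$, both $2-\rho/r_1$ and $(\delta/\rho)^{1/2}$ are positive supersolutions on $\delta\le\rho\le r_1$. Hence
\[|F_A|\le2f_1+f_0(\delta/\rho)^{1/2},\]
where $f_0$ and $f_1$ are the maxima of $|F_A|$ on the defect and on $\rho=r_1$. If $f_1/f_0\to0$, then $d_A\Phi/f_0$ converges at scale $\delta$ to a nonzero closed and coclosed form that tends to zero at infinity. The limiting connection is trivial, so this contradicts \eqref{vanish}.

Thus $|F_A|\le CM^2$, and the singularity of the limit is removable. The defect has $H^1=0$ and $A$ is close to the trivial connection there, so a Coulomb gauge on it has $|A|\le CM^2\delta$. Extending this gauge radially gives $|A|\le CM^2\rho$ and $|d\Phi|\le CM^2$. A radial gauge for $c_\infty$ obeys the same bounds. Patching with the convergent gauges, on annuli that shrink slowly at scale $1/M$, proves the last statement.
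\end{proof}

\begin{proposition}\label{core}
In a tame sequence with $m\to\infty$, let $z$ be a zero of $\Phi$. The limit about $z$ at scale $1/m$ is a BPS monopole or belongs to $N_1$. For every $\eta>0$ there is an $R$ such that, eventually,
\[\vf\ge(1-\eta)m,\qquad|\nabla\hat\Phi|\le\eta m\qquad\text{outside }B(z,R/m),\]
and $|\nabla\Phi|\le\eta m^2$ at distance at least $R/m$ from $\{z,p,q\}$.
\end{proposition}

\begin{proof}
By the definition of $\cA$ and Lemma \ref{invisible}, the limit about $z$ lives on $\R^3$. Lemma \ref{quantum} and Theorem \ref{models} identify it. Any limit about points $y$ with $m\,d(y,z)\to\infty$ then has $\mu=0$. It has $\vf=1+U$ and parallel $\hat\Phi$, by Lemma \ref{quantum} or Lemma \ref{three}. The estimates follow by contradiction. They hold up to $p$ and $q$ because the lifts converge smoothly, and up to the defect by Lemma \ref{invisible}.
\end{proof}

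\subsection{Linear theory}

\begin{lemma}\label{coercive}
Consider a tame sequence. Let $0\le T\le m/2$ if $m\to\infty$, and let $T=0$ otherwise. Then, eventually, $D_Tu=f$ is solvable for all $f$, with
\[\|u\|_{L^2}\le C\|f\|_{L^{6/5}} .\]
In particular the monopoles are regular.
\end{lemma}

\begin{proof}
By duality and the Kato and Sobolev inequalities, it is enough to bound $\|\nabla\xi\|+\|(\Psi+T)\xi\|+\|\xi\|$ by $C\|D_T^*\xi\|$. Suppose that this sum is one and $D_T^*\xi\to0$. By \eqref{weitz},
\[\|\xi\|^2+\delta^{-2}\int_{\text{defect}}|\xi|^2\]
stays away from zero. The second term is absent in the first geometry. So either $\xi$ at scale one, or $\delta^{1/2}\xi$ at scale $\delta$, is bounded in $L^6$ and does not tend to zero in $L^2_{loc}$. Work at that scale.

Suppose the rescaled mass is bounded. One obtains a nonzero solution of the limiting adjoint equation. At scale one the limit is a monopole on $S^3$, which is regular, so this is impossible. At scale $\delta$ the limit is trivial with constant $\Phi$. Each eigencomponent then satisfies $(\eth-is)\xi=0$ for a real constant $s$, with $\xi\in L^6$ and $s\xi\in L^2$. It vanishes by self-adjointness if $s\ne0$, and by \eqref{vanish} if $s=0$.

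Suppose the rescaled mass tends to infinity, and put $n=\Phi/m$. Away from $p$ and $q$, \eqref{apriori} shows that $|n|$ is locally bounded and tends to $1$ in measure. Since $\Delta|n|^2=2|\nabla n|^2$, also $\nabla n\to0$ in $L^2_{loc}$. The bound on $(\Psi+T)\xi$ makes the part of $\xi$ orthogonal to $n$ tend to zero in $L^2_{loc}$. The forms $\zeta=\langle\xi,n\rangle$ are locally bounded in $L^6$, and their derivatives in $L^{3/2}$. So they converge in $L^2_{loc}$ to a nonzero limit in $L^6$. Since $T\zeta$ is bounded in $L^2$, the rescaled $T$ stays bounded. Finally,
\[\langle D_T^*\xi,n\rangle=(\eth-iT)\zeta+O(|\nabla n||\xi|).\]
So the limit satisfies $(\eth-iT)\zeta=0$, point singularities being removable in $L^6$. This is impossible, as before.
\end{proof}

The estimate is scale invariant. On $\R^3$ it holds for every monopole, directly from \eqref{weitz}.

\begin{cor}\label{transplant}
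Let $c_\infty$ be a limit of a tame sequence at scale $1/\max(m,1)$. Let $u$ be a smooth $L^2$ solution of $d_1u=0$, or of $D_Tu=0$, at $c_\infty$. Then $u$ is a limit of solutions of the same equation along the sequence. After the rescaling that preserves $L^2$ norms, the convergence is global in $L^2$ and is smooth on compact sets away from the defect.
\end{cor}

\begin{proof}
Multiply $u$ by a cutoff $\chi$ that vanishes near infinity and near the defect point. One can keep $\|d\chi\|_{L^3}$ bounded while $\chi\to1$. By H\"older's inequality the error $d\chi\cdot u$ then tends to zero in $L^{6/5}$. Transfer $\chi u$ to the sequence and correct it by Lemma \ref{coercive}. A diagonal argument and elliptic regularity finish the proof.
\end{proof}

\section{The end of the moduli space}

Fix a smooth $\chi_0\ge0$ with $\chi_0(0)>0$ and support in $[-\frac14,\frac14]$. For large mass, the measure $\chi_0(\vf^2/m^2)\,d\mathrm{vol}$ is supported in a ball of radius $O(1/m)$, by Proposition \ref{core}. Its Riemannian centre of mass is the \emph{centre} $x$ of the monopole. In the second geometry, when $m\le2m_-$, first push the measure forward by $\pi$, so that $x\in S^3$. The two definitions agree away from the defect.

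\begin{lemma}\label{charts}
There are $R_1$ and $K$ with the following properties, in the first geometry and on $\cA\setminus\cE$ for small $\delta$. All monopoles with $m\ge K$ are regular, and $m$ is a submersion there. Moreover:
\begin{enumerate}
\item[(a)] $(m,x)$ is a local diffeomorphism where $m\,d(x,\{p,q\})\ge R_1$.
\item[(b)] For fixed $m\ge K$, the monopoles with $m\,d(x,p)\le R_1$ form a closed three-ball. Its boundary is mapped by $x$ diffeomorphically onto a sphere about $p$. The same holds at $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Argue along tame sequences with $m\to\infty$. Regularity is Lemma \ref{coercive}. The functionals $dm$ and $m^{1/2}dx$ are uniformly bounded on $L^2$, as one sees by differentiating their definitions.

Let $\chi$ vanish near $p$ and $q$, and equal one outside slightly larger balls. Then $d_1(0,\chi\Phi/m)=-d_A(\chi\Phi/m)$. This is as small as desired in $L^{6/5}$, because $\nabla\Phi/m\to0$ in $L^2$ on the support of $\chi$. Correcting it gives a solution $u_0$ of $d_1u_0=0$ with $dm(u_0)\to1$. Its $L^2$ norm on balls of radius $O(1/m)$ tends to zero. On the other hand, $dm$ tends to zero on the solutions given by Corollary \ref{transplant}, since these concentrate at a point.

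If $m\,d(x,\{p,q\})\to\infty$, the limit is a BPS monopole. On $u_0$ and the three transplanted translations, the matrix of $(dm,m^{1/2}dx)$ tends to an invertible diagonal matrix. The moduli space has dimension four, so (a) holds for large $R_1$ and $K$.

The same argument on $\R^3$ shows that the centre map $\bar x:N_1/S^1=\R^3\to\R^3$ is a local diffeomorphism outside a compact set. It is proper and commutes with rotations. So for large $R_1$ the set $|\bar x|\le R_1$ is a round ball, and $\bar x$ is a diffeomorphism on its boundary. Fix such an $R_1$.

Now frame the monopoles by a unit vector in $L_p$. Framed in this way, the model monopoles again form a copy of $\C^2$ with its circle action. For $m\,d(x,p)\le2R_1$ and large $m$, rescaling and retraction give an equivariant map $\Pi$ to this $\C^2$. By Corollary \ref{transplant} and the solution $u_0$, the map $(m,\Pi)$ is a submersion between five-manifolds. By Proposition \ref{core} and Lemma \ref{compact}, it is proper over a neighbourhood of $|\bar x|\le R_1$. So it is a finite covering there.

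The fibre over $(m,0)$ is finite and circle invariant, so it consists of reducibles. Exactly one reducible of mass $m$ has its zeros near $p$. The covering therefore has one sheet. In this chart the rescaled centre converges to $\bar x$ in $C^1$, since the transplanted solutions and $u_0$ span the tangent spaces. This proves (b).
\end{proof}

\begin{proposition}\label{collar}
For large $K$, the part $m\ge K$ of $\M$ is diffeomorphic to $[K,\infty)\times Y$. One $K$ serves for a compact family of metrics.
\end{proposition}

\begin{proof}
The function $m$ is a proper submersion there. Remove from a level set the two balls of Lemma \ref{charts}(b). The rest is a covering of $Y$ minus two balls. It has one sheet over the boundary, hence everywhere. Gluing back two three-balls gives $Y$.
\end{proof}

\begin{proposition}\label{manifold}
Part (1) of Theorem \ref{main} holds, and $\sign\M$ depends only on the oriented manifold $Y$.
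\end{proposition}

\begin{proof}
The irregular monopoles form a compact set. At a reducible, $d_1$ splits into an abelian part, which is onto, and a complex linear part of complex index two modulo gauge. Non-surjective operators of the second kind have real codimension six. So a small equivariant Kuranishi perturbation, linear in the normal directions, makes all reducibles regular. A further small perturbation on the irreducibles makes every solution regular. The same can be done in one-parameter families.

The solutions framed in $L_p$ then form a five-manifold with a semifree circle action, whose fixed set is a line. Near that line the quotient $\M$ is modelled on $\R\times\C^2/S^1=\R^4$. So $\M$ is a manifold, and Proposition \ref{collar} describes its end.

Choose a framing of $Y$ that is Euclidean near $p$ and $q$. It identifies $\Lambda^1\oplus\Lambda^0$ with the quaternions. Up to terms of order zero supported away from $p$ and $q$, the operator $D$ commutes with right multiplication by quaternions. Its index bundle over the irreducible configurations modulo gauge therefore has $w_1=w_2=0$. That space is connected, so the determinant line orients all of $\M$ up to one overall sign, which is fixed on the end. The reducibles have codimension three, so $w_1$ and $w_2$ vanish on all of $\M$.

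Given two choices of data, a diffeomorphism makes the points and the germs of the metrics at them agree. Join the metrics and the perturbations by a generic path. This gives an oriented cobordism, which is a product on the end by Proposition \ref{collar}. The two signatures are therefore equal.
\end{proof}

Along the line of reducibles, the framed moduli space is also oriented by $\partial_t$ and the complex structure of the normal space. This agrees with the chosen orientation up to a universal sign, since the comparison can be made in the chart $\Pi$ of Lemma \ref{charts}.

\section{The contribution of the flat connections}

\subsection{Splitting the moduli space}
From now on $\M$ is the moduli space of $Y_\delta$, with $\delta$ small. Put
\[\mathcal X=([K,m_-]\times S^3)\cup([m_-,m_+]\times\Omega)\cup([m_+,\infty)\times Y_\delta).\]
Let $\cR$ be the set of $c\in\cA\setminus\cE$ with $m\le K$ or $(m,x)\in\mathcal X$. It is closed and lies in the interior of $\cA\setminus\cE$. It consists of regular monopoles and contains all the reducibles. The proof of Proposition \ref{collar} identifies its part $m\ge K$ with $\mathcal X$, by the map $(m,x)$ away from $p$ and $q$.

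Let $W$ be the closure of $\M\setminus\cR$, perturbed in its interior if necessary. It is a compact four-manifold of irreducible configurations. Its boundary is
\[Z=(\{m_+\}\times Y^\circ)\cup([m_-,m_+]\times\partial B_1)\cup(\{m_-\}\times B_1)\cong Y .\]

\begin{proposition}\label{split}
For small $\delta$, $\sign\M=\sign W$.
\end{proposition}

\begin{proof}
By Novikov additivity it is enough to show that the part $m\le2K$ of $\cR$ has signature zero. As $\delta\to0$, members of $\cR$ with bounded mass converge to monopoles on $S^3$, by Lemma \ref{invisible}. Restriction to $\Omega$ and retraction give an equivariant map of framed moduli spaces. By Corollary \ref{transplant} it is a local diffeomorphism, and it preserves $m$ up to a $C^1$-small error. So the part in question is diffeomorphic to a finite covering of a truncation of $\M(S^3)$.

Over the component containing the reducibles there is one sheet. Indeed the fibre over a reducible consists of reducibles, and a local diffeomorphism between intervals is injective. This component has signature zero, because a reflection of $S^3$ combined with $\Phi\mapsto-\Phi$ reverses its orientation.

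Any other component is closed and spin, and the rotation group $SO(3)$ acts on it. If the action fixed an irreducible monopole, it would lift to $E$. It would then lift to the degree one bundle $\Phi^\perp$ on a small sphere about $p$, which is impossible. By the Atiyah--Hirzebruch theorem \cite{AHi} the component has signature zero, and so do its finite coverings.
\end{proof}

\subsection{Collision of the singular points}
In this subsection the metric on $Y$ is fixed. After scaling, it contains a Euclidean ball $B_4(o)$. The points $p,q$ are the ends of a segment $\gamma$ of length $2\e$ centred at $o$. Configurations are framed at a point $y_1\in\partial B_3(o)$ off the line of $\gamma$.

A \emph{thickening} is an equation
\[\bog(c)=\iota(c)w,\qquad w\in O,\]
where $O$ is a finite-dimensional vector space. The linear map $\iota(c)$ takes values in forms supported outside $B_4(o)$, and depends only on the framed restriction of $c$ to $Y\setminus B_2(o)$. It is built from smooth forms in local slices by a partition of unity, so it is a gauge equivariant compact perturbation. The same equation makes sense for smooth configurations and for those singular at $p$ and $q$.

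Let $\cT$ be a small neighbourhood, in the framed moduli space of smooth solutions, of a compact set of regular solutions that have $\Phi=0$ on $B_4(o)$. Let $N\subset N_2$ be a large open disc bundle. For a singular solution define $\Pi=(\Pi_{out},\Pi_{in})\in\cT\times N$ as follows.
\begin{itemize}
\item $\Pi_{out}$ restricts $(c,w)$ to $Y\setminus B_2(o)$ and retracts.
\item $\Pi_{in}$ transports the frame radially to $\partial B_{2\e}(o)$, restricts to that ball, rescales and retracts. For members of $N_2$ the frame is transported in from infinity.
\end{itemize}
Let $\cT_\e$ be the open set of solutions on which $\Pi$ is defined.

\begin{lemma}\label{cover}
For small $\e$, the solutions in $\cT_\e$ are regular, and $\Pi:\cT_\e\to\cT\times N$ is a proper local diffeomorphism.
\end{lemma}

\begin{proof}
Take a sequence in $\cT_\e$ with $\e\to0$. The maximum principle gives $\vf\le C+U$ on $B_3(o)$. The proof of Lemma \ref{quantum} applies to the limit at scale $\e$. That limit is close to $N$ on a ball, so it belongs to $N_2$. In particular it has $\vf=o(1/r)$ at infinity.

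The maximum principle on the neck now shows that the limit at scale one has bounded $\Phi$. So it has finite energy, and it extends smoothly over $o$ \cite{SS}. If the neighbourhoods were chosen small, this limit is close to the given compact set also on $B_2(o)$, by the maximum principle once more. Both limits therefore lie on the zero sections of the tubular neighbourhoods. For small $\e$ no solution approaches the lateral boundary of these neighbourhoods. Together with Lemma \ref{compact}, this gives properness.

Next consider the linearized equation, together with the gauge condition $d_0^*u=0$ on $B_2(o)$. Measure right-hand sides in $L^{6/5}$ on $B_2(o)$, and in a high Sobolev norm outside $B_{1/2}(o)$. An approximate right inverse is obtained in two steps. First solve on $B_2(o)$, using \eqref{weitz} for compactly supported sections, and cut off in the annulus $1<r<\frac32$. The remainder is supported outside $B_1(o)$. Solve for it with the limiting operator, which is onto, and cut off at a small radius $\eta$. The error has norm $O(\eta^{3/2})+o(1)$. So there is a uniformly bounded right inverse.

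As in Corollary \ref{transplant}, tangent vectors of $\cT$ and of $N_2$ can now be transplanted, with convergence in $L^2$. For such a solution $u$, elliptic estimates on the neck give $|u|\le Cr^{-3/2}\|u\|$. Along the ray used to transport the frame,
\[\e^{1/2}\int_{R\e}^1|u|\,dr\le CR^{-1/2}\|u\| .\]
Hence the matrix of $(d\Pi_{out},\e^{1/2}d\Pi_{in})$ on the transplanted vectors tends to the identity. Both manifolds have dimension $7+\dim O$, so $\Pi$ is a local diffeomorphism.
\end{proof}

Choose an $SO(3)$-equivariant thickening that is regular at all irreducible flat connections. This is possible because, by unique continuation, no cokernel element vanishes outside $B_4(o)$. Let $\cT$ be a neighbourhood of these flat connections.

\begin{lemma}\label{one}
For small $\e$, $\Pi:\cT_\e\to\cT\times N$ is an equivariant diffeomorphism. It preserves orientations up to a universal sign, when $\cT$ is oriented as in Theorem \ref{taubes}.
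\end{lemma}

\begin{proof}
Join a flat connection in a given component of $\cT$ to the trivial connection by an arc $c_s$, $0\le s\le1$, of connections that are flat on $B_4(o)$. Take the arc to be embedded in the space of framed restrictions. Write $\bog(c_s)=s(1-s)f_s$. Enlarge $O$ by a summand $O'$, no longer equivariantly. Use one section extending $f_s$, and further sections that make the equation regular along the arc. The arc then lifts to an arc of regular solutions.

Near the flat connection, choose the new retraction to preserve the $O'$ coordinate, and to agree with the old one where that coordinate vanishes. The trivial connection is regular for the original equation, so $(w,\Phi(y_1))$ are coordinates near it. Use these as the retraction there. By Lemma \ref{cover}, the number of sheets and the orientation sign may be computed over the point formed by the trivial connection and a dipole.

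The fibre over this point consists of framed monopoles, with $w=0$ and $\Phi(y_1)=0$, that $\Pi_{in}$ sends to the dipole. It is finite and invariant under the circle that fixes the dipole. So it consists of reducibles. The condition $\Phi(y_1)=0$ determines $t$, and $\Pi_{in}$ determines the frame up to the stabilizer. This reducible does lie in $\cT_\e$, so there is exactly one sheet.

On the subspace $w=0$, the derivative of $\Pi$ at this point is circle equivariant. It sends $\partial_t$ to the axis of the dipole and is complex linear on the remaining summand. Its sign is universal by the remark after Proposition \ref{manifold}. Transporting the orientation from the trivial connection along the arc is the spectral flow convention.
\end{proof}

Return to $W$. Let $a_p,a_q\in H^2(W)=H^2(W,Z)$ be the Euler classes of $L_p,L_q$.

\begin{proposition}\label{flat}
$\langle a_p^2+a_q^2,[W]\rangle=\pm8\lambda(Y)$.
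\end{proposition}

\begin{proof}
Let $S_p,S_q$ be small spheres about $p,q$. On $W\times S_p$ the universal bundle is $\R\oplus\Phi^\perp$. Its Pontryagin class is $(s+a_p)^2$, where $s$ generates $H^2(S_p)$, and similarly at $q$. Since $S_p+S_q$ bounds in $Y^*$, integration over it gives $2(a_p+a_q)=0$. So $a_p^2+a_q^2=\frac12e^2$ rationally, where $e=a_p-a_q$.

Let $\mathcal Z$ be the set of configurations for which $\Phi$ has a zero on $\gamma$. Outside $\mathcal Z$, the bundle $\Phi^\perp$ along $\gamma$ identifies $L_p$ with $L_q$. So $e$ has a canonical lift supported on $\mathcal Z$. A monopole in $\mathcal Z$ belongs to $\cA$, and it lies in $W$ exactly when it lies in $\cE$. Thus $\langle e^2,[W]\rangle$ is computed in a neighbourhood of the compact set $\cE\cap\mathcal Z$.

Fix $\delta$. Move $q$ along $\gamma$ into the flat region about $p$, adjusting the metric outside $B_2$ so that it stays flat near $q$. Then let the two points collide along a segment. By the second part of Lemma \ref{three}, if $\delta$ was small enough, the monopoles in $\mathcal Z$ never meet the frontier of $\cE$. The mass is bounded on $\cE$. So $\cE\cap\mathcal Z$ stays compact, and by cobordism the number does not change.

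As $\e\to0$, a sequence in $\cE\cap\mathcal Z$ has a limit at scale $\e$ with a zero on $\gamma$. This limit lies in a fixed compact part of $N_2$. As in Lemma \ref{cover}, the limit at scale one is a smooth monopole on $Y$. It is therefore flat with parallel $\Phi$, and it is irreducible by the definition of $\cE$. So for small $\e$ all of $\cE\cap\mathcal Z$ lies in the chart of Lemma \ref{one}.

In that chart the monopoles are the zeros of $w$, and $w$ is uniformly close to $w\circ\Pi_{out}$. Replace $w$ by the pullback of a generic equivariant perturbation of $w$ on $\cT$. After division by $SO(3)$, the zero set consists of copies of $N$. Their signed number is $\pm2\lambda(Y)$ by Theorem \ref{taubes}.

On the zero section of $N$, the bundles $L_p$ and $L_q$ are homogeneous of weights $1$ and $-1$. So $e$ has degree $\pm4$ there. The zero section has self-intersection $\pm2$, so $\langle e^2,[N]\rangle=\pm8$. Hence $\langle e^2,[W]\rangle=\pm16\lambda(Y)$.
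\end{proof}

\section{The signature formula}

It remains to compute the relative Pontryagin number of $W$. The family $D$ over $W$ will be suspended to a four-manifold $V$ and then extended over a closed base.

\subsection{Gapped operators}
Let $V$ be a complete spin four-manifold. Let $\eth_V$ be its Dirac operator twisted by an $SU(2)$ bundle $\cS$, plus an odd self-adjoint term of order zero. A \emph{datum} is a graded Hermitian bundle $\cF=\cF^0\oplus\cF^1$ with a connection and an odd self-adjoint endomorphism $\alpha$. It defines $P=\eth_V+\alpha$ on the graded tensor product. Let $P^+$ be the part of $P$ acting on even sections. In three dimensions, $D_T$ and its adjoint form an operator of the same kind, with $\alpha$ given by $\Psi+T$.

Where $\alpha$ is invertible put $J=\alpha/|\alpha|$. Call the datum \emph{gapped}, at mass $m$, where
\[|\alpha|\ge m/4,\qquad\textstyle\sum_i|\nabla_iJ|\le m/4 .\]
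For fixed $J$ this condition is convex in $|\alpha|$ and in the connection. The anticommutator of $\eth_V$ with $\chi J$ is Clifford multiplication by $\nabla(\chi J)$. Pairing $Pu$ with $\chi Ju$ therefore gives, for $\chi\ge0$ supported in the gapped region,
\begin{equation}\label{agmon}
\frac m4\int\chi|u|^2\le2\int\chi|Pu||u|+\int|d\chi||u|^2 .
\end{equation}

The next lemma is the excision argument of Gromov and Lawson \cite{GL}, combined with the families index theorem \cite{AS}.

\begin{lemma}\label{index}
Consider a compact family of data, gapped outside a compact set. The operators $P^+$ are Fredholm. If the manifold and the data are changed sufficiently far into the gapped region, and remain gapped there, then cutting off sections identifies the two index bundles. Moreover
\[\ch\Ind P^+=\pm\int_V\hat A(V)\ch(\cS)\ch(\xi),\]
where $\xi=[\cF,\alpha]$ is taken in $K$-theory with compact supports.
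\end{lemma}

\begin{proof}
The Fredholm property follows from \eqref{agmon}. Make the family surjective by adding finitely many compactly supported sections. Apply \eqref{agmon} with slowly varying $\chi$. It shows that approximate solutions of either equation, or of its adjoint, have almost all their $L^2$ norm in a fixed compact set. So the changed family is also uniformly surjective, and cutting off and projecting identifies the kernels.

For the formula, add a summand with $\alpha=m$ to make $\cF^1$ trivial. Far out, identify $\cF^0$ with $\cF^1$ by $J$, and deform to the trivial datum. Then replace $V$ by the double of a large compact part, and apply \cite{AS}.
\end{proof}

\subsection{A cobordism}
Choose a connected spin cobordism $V_0$, relative to the boundary sphere, from $B_1$ to $Y^\circ$. After connected sums with $S^1\times S^3$ or $S^2\times S^2$, its Euler characteristic is one. The vertical vector field then extends over $V_0$ without zeros. Its orthogonal complement is spin, so the Euclidean framing on the bottom and sides extends over $V_0$. This defines a framing $\tau$ of $Y^\circ$. By \eqref{hirz},
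\[p_1(\tau)=-3\sign V_0 .\]

The manifold $V$ will be obtained from $S^3\times\R$, with coordinate $h$ on $\R$, by inserting a copy of $V_0$ of size $\delta$ near $h=0$. It is $Y_\delta\times\R$ above the insertion and $S^3\times\R$ far below it. The function $\rho$ and the collapse map $\pi$ extend to $V$. So far the metric on $\check Y$ has been arbitrary. It is now chosen.

\begin{lemma}\label{cobordism}
There are metrics on $\check Y$ and $V$, a bundle $\cS$ and an operator $\eth_V$ with the following properties, for small $\delta$.
\begin{enumerate}
\item[(a)] On the positive end, $\eth_V$ is the product operator associated with an operator $\eth'$ on $Y_\delta$. The operator $\eth'$ is joined to $\eth$ by a path that changes only the twisting connection on $S$, and only on the defect.
\item[(b)] $\|u/\rho\|\le C\|\eth_Vu\|$, uniformly in $\delta$. The same estimate holds along the path in (a), for $u$ supported in $Y^\circ$.
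\item[(c)] Relative to the framing, $c_2(\cS)=\pm\frac12\sign V_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Dirac operator of the unit two-sphere has no spectrum in $(-1,1)$. Consider a self-adjoint twisted Dirac operator on a three-manifold with an end $S^2\times\R_+$, where the twisting is trivial. If it has no $L^2$ kernel, it is invertible. Separation of variables then gives
\begin{equation}\label{weights}
\|e^\psi u\|\le C\|e^\psi\eth u\|,
\end{equation}
uniformly for weights $\psi$ depending on the end coordinate with $|\psi'|\le\frac12$.

Start with any metric $g_0$ on $\check Y$ that is Euclidean at infinity. Make $\check Y$, $\R^3$ and the punctured $S^3$ cylindrical by conformal changes, keeping the twisting connections fixed. By conformal covariance and \eqref{vanish}, estimate \eqref{weights} applies to all three. With $e^\psi=\rho^{-1/2}$ it becomes $\|u/\rho\|\le C\|\eth u\|$.

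Attach cylindrical ends to $V_0$. Outside a compact set the result is covered by three products: the cylindrical $\check Y$ times $\R_+$, the cylindrical $\R^3$ times $\R_-$, and $S^2\times\R_+\times\R$. The three product operators are invertible. For a partition with $\sum\chi_j^2=1$ one has
\begin{equation}\label{ims}
\textstyle\sum_j\|P(\chi_ju)\|^2=\|Pu\|^2+\sum_j\|\,|d\chi_j|\,u\|^2 .
\end{equation}
So any twisted Dirac operator extending the product operators is Fredholm. Changing $c_2(\cS)$ by one changes its index by one, so the index can be made zero. A compactly supported term of order zero then makes it invertible. Indeed, by unique continuation a kernel element and a cokernel element are nonzero on a common open set, and a small perturbation there lowers the dimension of the kernel.

Give $\check Y$ the metric, conformal to $g_0$, that follows the cylinder for a length $\Lambda$ and then becomes Euclidean. Truncate the four-manifold in the same way, shrink it by $\delta$, and glue it to $(S^3\setminus B_\delta)\times\R$. On both sides of the neck the estimate in (b) holds with a constant independent of $\Lambda$ and $\delta$. For large fixed $\Lambda$, \eqref{ims} gives it globally.

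The negative end now carries a conformal change of $S^3$ supported in $B_\delta$. Undo it slowly over a long interval of $h$. Each slice satisfies the estimate, and the terms involving the $h$-derivative of the metric are absorbed. So the estimate persists, again by \eqref{ims}.

For the path in (a), twist by the Levi-Civita connections of metrics that interpolate conformally between the chosen metric and a constant multiple of $g_0$. Up to bounded conformal factors, each operator on the path is the operator $\eth$ of such a metric. So it is invertible on $Y_\delta$ and satisfies the estimate on $Y^\circ$.

Finally, if $c_2(\cS)$ were zero, $\eth_V^+$ would be homotopic through Fredholm operators to $d^*+d^+$ or its adjoint, with the term in $\nu$ added. That term moves the constant mode in the same direction on both ends. By \cite{APS} the index would be $\pm\frac12(\chi(V)+\sign V)=\pm\frac12\sign V_0$. The actual operator is invertible by (b), and (c) follows.
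\end{proof}

\subsection{Standard data}
On $\R^3$ take the BPS monopole with potential $\Psi+\frac12$. A trivial summand with potential $1$ may be added. On $\R^4$ take its suspension, with $\cF^0=\cF^1$ and with $\alpha$ given by $\Psi+\frac12+i\eta h$. Both data are denoted by $\beta$. For small fixed $\eta$ they are gapped outside a ball of some radius $R_0$. Choose $\eta$ and $R_0$ so that this remains true after pulling back by $\pi$.

The four-dimensional operator is the graded product of $D_{1/2}$ with $\partial_h+\eta h$. In both dimensions the model operator is therefore onto. Its kernel is $H\otimes\C^2$, where $\dim H=2$ and $\C^2$ is the twisting fibre. The kernels of $D_T$ depend continuously in $L^2$ on $T\in[0,\frac12]$, by Theorem \ref{models}(a) and the proof of Corollary \ref{transplant}. Pairing with compactly supported sections gives a continuous family of maps $\ell_T$ to $H\otimes\C^2$ that are isomorphisms on these kernels. Take them to act as the identity on the factor $\C^2$. Write $\ell$ for $\ell_{1/2}$, and also for its product with a bump function of $h$.

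For large $h_0$, let $V^\circ$ be the part of $V$ over $Q=B_1\times[-h_0,h_0]$. Let $\partial_-Q$ be the bottom and sides of $Q$. Put
\[W'=(\{m_+\}\times V^\circ)\cup([m_-,m_+]\times\partial_-Q)\cup(\{m_-\}\times Q).\]
Its boundary is a copy of $Z$ at height $h_0$. For $(m,x)\in W'$, place $\beta$ about $x$ at scale $1/m$, using normal coordinates and the framing. On the last piece do this in $S^3\times\R$ and pull back by $\pi$. Call the result $\beta_{m,x}$.

Transfer $\ell$ in the same way, omitting the defect from the pairing on the last piece. It takes values in $H\otimes\cS_x$ on the first piece and in $H\otimes\C^2$ on the others. The same notation is used in three dimensions for $(m,x)\in Z$.

\begin{lemma}\label{stable}
There are $R$ and $\eta'>0$ such that the following holds for small $\delta$, independently of $h_0$. Suppose a datum is uniformly within $\eta'm$ of $\beta_{m,x}$ up to distance $R/m$ from $x$, and is gapped beyond distance $R_0/m$. Then $(P^+,\ell)$ has no kernel and no cokernel. This applies to $\eth_V$, and in three dimensions to every operator on the path of Lemma \ref{cobordism}(a).
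\end{lemma}

\begin{proof}
Otherwise take unit elements of the kernel or cokernel along a sequence with $R\to\infty$, $\eta'\to0$ and $\delta\to0$. Rescale by $m$. By \eqref{agmon}, no $L^2$ mass escapes to infinity.

If $m=m_-$, the defect may lie at bounded distance. The coefficients of the datum are bounded near it, so Lemma \ref{cobordism}(b) bounds $u/\rho$ in $L^2_{loc}$. Hence no mass is lost at the defect, and the limiting equation holds across it. In all other cases the rescaled geometry converges smoothly to Euclidean space. The limit is a nonzero element of the kernel or cokernel of the model pair $(P^+,\ell)$, a contradiction.
\end{proof}

Call the ball of radius $R/m$ about $x$ the \emph{core}. Extend $\beta_{m,x}$ from the core to all of $V$ by keeping $\cF^1$ trivial, identifying $\cF^0$ with it by $J$, and interpolating to the trivial datum. The extension is gapped. This gives the \emph{standard family} over $W'$.

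\subsection{Closing up the family}

\begin{proposition}\label{close}
There is a family of data on $V$, with the lines over $p$ and $q$ removed, parametrized by $\hat W=W\cup-W'$, such that
\[\langle\ch_2\Ind P^+,[\hat W]\rangle=p_1(W,\tau)\pm\tfrac13p_1(\tau).\]
Over $W$ its class $\xi$ is the suspension of the class of $\Psi+m/2$. Over $W'$ it is the standard family.
\end{proposition}

\begin{proof}
By Proposition \ref{core} and Lemma \ref{invisible}, a monopole in $Z$ is uniformly close on its core to the BPS monopole. Two gauges that exhibit this differ by a transformation close to the identity, since the BPS monopole is irreducible. So the gauges can be chosen continuously over $Z$, and the maps $\ell_T$ are defined there. The family is now changed in four steps. Throughout, the operator paired with these maps stays invertible over $Z$, so the relative index class does not change.

\smallskip
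(i) \emph{Shifting the potential.} The index bundle of $D$ over $W$ is $TW$. Over $Z$, Lemma \ref{coercive} and Corollary \ref{transplant} show that $(D_T,\ell_{T/m})$ is onto for $0\le T\le m/2$. It has index zero and so is invertible.

For $T=0$ the kernel is close in $L^2$ to the BPS kernel. So, up to a constant matrix, three components of $\ell_0$ are close to $m^{1/2}dx$ in the framing $\tau$, and the fourth is real. Two coframes with three components in common are homotopic up to the sign of the fourth. Thus $\ell_0$ is homotopic to the coframe $(dx,\pm dm)$, and the relative number $\ch_2$ equals $p_1(W,\tau)$. Now take $T=m/2$ over all of $W$.

\smallskip
(ii) \emph{Opening the singular points.} Make the metric cylindrical on very small punctured balls about $p$ and $q$, by a conformal change. The operator becomes a Dirac operator with potential. On the unit cylinder its coefficients converge to the abelian connection and the parallel potential $\operatorname{diag}(\frac12,0,-\frac12)$. The limiting operator is invertible. On the outer components this is due to the potential, and on the middle one to the spectral gap of $S^2$.

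Square integrability on the cylinder means $\int|u|^2/r<\infty$ in the original metric. This holds for sections with smooth lifts. Conversely, a solution of $D_T$ or $D_T^*$ with this property has an $L^2$ lift, which extends smoothly over the fixed point. So kernels and cokernels are unchanged, also after adding compactly supported sections.

Near $p$ and $q$ the potential is invertible, and its sign $J$ has eigenvalues $1,1,-1$. Deform the potential linearly to $mJ$ on the ends. The limiting operators remain invertible. Over $Z$ make this deformation on balls of fixed size about $p$ and $q$. Also deform $\eth$ to $\eth'$. By Proposition \ref{core}, Lemma \ref{stable} applies over $Z$ throughout, with \eqref{agmon} taken in the original metric.

Next add a bundle $E'$ of large rank, with potential $m$, so that the total bundle over $W\times Y^*$ is trivial. The cores over $Z$ deform to a three-complex, or are pulled back from one. So $E'$ can be trivialized on them, and the trivialization of the total bundle can be made to agree there with that of $\beta$. Take the connection on $E'$ to be trivial on the cores. Call the total potential $\Psi'$.

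\smallskip
(iii) \emph{Suspension.} Take the graded product with $\partial_h+\vartheta(h)$. Here $\vartheta$ is bounded and nondecreasing, and equals $\eta m^2(h-h_0)$ on a very long interval about $h_0$. This operator is onto with one-dimensional kernel, so the index bundle is unchanged. The product is the operator of the datum $\Psi'+i\vartheta$ on $Y^*\times\R$.

This datum is gapped outside a compact set. Over $Z$ it satisfies the hypotheses of Lemma \ref{stable}, by Proposition \ref{core}. Far below $h_0$, deform $\Psi'$ slowly to zero and the connection to the trivial one. For large $h_0$ the datum then extends trivially over the rest of $V$. By Lemma \ref{index} the relative index class is unchanged.

\smallskip
(iv) \emph{Matching with the standard family.} Over a collar of $Z$, interpolate so that the datum equals $\beta_{m,x}$ on the core. This is a uniformly small change, and it preserves the gap. Now $\cF^1$ is trivial, compatibly with the core, and outside the core $J$ identifies $\cF^0$ with $\cF^1$. So $(\cF,J)$ is identified with the standard pair. Interpolate the connection and $|\alpha|$ linearly. By convexity, Lemma \ref{stable} applies throughout. The family now continues over $W'$.

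\smallskip
By Lemma \ref{stable}, the index bundle over $W'$ is $H\otimes\cS$ on $V^\circ$ and is trivialized elsewhere. Its relative $\ch_2$ is $-2c_2(\cS)$. By Lemma \ref{cobordism}(c) this is $\pm\sign V_0=\mp\frac13p_1(\tau)$.
\end{proof}

\begin{proposition}\label{evaluate}
For the same family,
\[\langle\ch_2\Ind P^+,[\hat W]\rangle=\pm\tfrac83\Theta(Y,\tau)\pm\langle a_p^2+a_q^2,[W]\rangle .\]
\end{proposition}

\begin{proof}
The fibre is a connected open four-manifold and $c_1(\cS)=0$. So $\hat A(V)\ch(\cS)=2$ in cohomology. By Lemma \ref{index}, the left side is $\pm2\int\ch_4(\xi)$.

Let $Y_0$ be $Y$ minus the balls bounded by $S_p$ and $S_q$. Put
\[G=\big(W\times(S_p\sqcup S_q)\big)\cup\big((Z\times Y_0)\setminus\text{cores}\big).\]
On $G$ the potential $\Psi+m/2$ is invertible. Its negative eigenspace is a line bundle $L$, equal to $\Phi^\perp$ or its conjugate.

On all the cores over $W'$, the datum is pulled back from one ball in $\R^4$. Collapse these cores onto that ball, which has no cohomology in the degrees concerned. On what remains, $\xi$ is the suspension of the class of a Hermitian potential. Such a class is, up to sign, the coboundary of the negative eigenbundle. Therefore
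\begin{equation}\label{cube}
\int\ch_4(\xi)=\pm\frac16\int_Gc_1(L)^3 ,
\end{equation}
where $c_1(L)$ is represented by a form that is pulled back from $S^2$ along the boundary of the cores.

Let $B_\gamma\subset\Omega$ be a ball containing $\gamma$ and disjoint from the cores. Since $Z$ is a homology sphere, the form can be taken on $Z\times(B_\gamma\cap Y_0)$ to be pulled back from the second factor. This part contributes nothing. On $W\times S_p$ one has $c_1(L)=\pm(s+a_p)$, and likewise at $q$ with the same signs. These two parts contribute $\pm3\langle a_p^2+a_q^2,[W]\rangle$ to the integral on the right of \eqref{cube}.

There remains $G'=(Z\times(Y\setminus B_\gamma))\setminus\text{cores}$. Identify $Y\setminus B_\gamma$ with the radial compactification of $\check Y$, rescaled by $\delta$, by a map that is the identity near $Y^\circ$. Define the Gauss map using $\pi$. A propagator $\omega$ can be chosen equal to the pullback of the area form by this map, except where $\rho(x)\le\frac13$ and $\rho(y)\le\frac12$. Indeed that region of $C_2$ has the homology of $S^2$, so the obstruction to extending the form over it vanishes.

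The part of $G'$ over the top face $Y^\circ$ is the region $x\in Y^\circ$ of $C_2$, less a collar of the diagonal face. Use $\omega$ there, and use the pullback of the area form by the Gauss map over the other two faces. This gives a closed form on $G'$ with the required boundary values. The integral of its cube is $\Theta(Y,\tau)$.

The form has period one on the spheres surrounding the cores, and these spheres generate $H_2(G';\R)$. The BPS eigenbundle has degree $\pm2$, so $c_1(L)=\pm2[\omega]$. Since $H^1(Z\times S^2)=0$, the boundary conditions leave no ambiguity in the integral. Thus $G'$ contributes $\pm8\Theta(Y,\tau)$. Multiplying the contributions by $2/6$ gives the result.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Part (1) is Proposition \ref{manifold}. By the same proposition, the signature may be computed on $Y_\delta$. Combine Propositions \ref{split}, \ref{flat}, \ref{close} and \ref{evaluate} with \eqref{hirz} and Theorem \ref{theta}. There are universal signs $\varepsilon_1,\varepsilon_2,\varepsilon_3$ such that
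\[3\sign\M+p_1(\tau)=\varepsilon_1\tfrac83\big(6\lambda(Y)+\tfrac14p_1(\tau)\big)+8\varepsilon_2\lambda(Y)+\tfrac13\varepsilon_3\,p_1(\tau).\]
The signs are determined by this equation itself. Replace $V_0$ by its connected sum with a K3 surface and eleven copies of $S^1\times S^3$. This changes $p_1(\tau)$, but changes neither $\sign\M$ nor $\lambda(Y)$. So $1=\frac23\varepsilon_1+\frac13\varepsilon_3$, which forces $\varepsilon_1=\varepsilon_3=1$. Hence
\[3\sign\M=(16+8\varepsilon_2)\lambda(Y).\]
The Poincar\'e sphere has $|\lambda|=1$, so $16+8\varepsilon_2$ is divisible by three. Thus $\varepsilon_2=1$, and $\sign\M=8\lambda(Y)$. \qed

\end{document}
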